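\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title[Short periods for nonlinear Anosov maps]
{Short quantum periods and strong scars for nonlinear Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the logarithmic bounds of quantum chaos are attained by
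nonlinear systems. There are explicit real analytic Anosov maps of the
four dimensional torus, not $C^1$ conjugate to any affine map, whose
standard quantization is exactly periodic, with period $O(|\log h|)$,
along a sequence $h\to0$. Their eigenvalue multiplicities are of the
order of B\'erard's bound. They also have eigenstates which put, in the
limit, a quarter of their mass on a fixed point, a quarter on a
Lagrangian torus and a half on the whole phase space. For generic maps of
the same form the spectrum is simple, and the logarithmic rate of quantum
ergodicity is attained.
\end{abstract}

\maketitle

\section{Introduction}
A central difficulty in quantum chaos is that the classical dynamics
controls the quantum evolution only up to the Ehrenfest time, which is
logarithmic in Planck's constant. The general estimates for chaotic
systems therefore gain only a logarithm, and one would like to know
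whether this reflects the truth or just the method.

There are two basic estimates of this type. On a compact negatively curved
manifold of dimension $d$, B\'erard's theorem bounds the remainder in
Weyl's law, and with it the multiplicity of an eigenvalue of frequency
$k$, by $O(k^{d-1}/\log k)$ \cite{Be}. Zelditch's theorem bounds the
variance in the Quantum Ergodicity Theorem by $O(1/\log k)$ \cite{Z}. For
a quantized Anosov map of $\bbT^{2d}$ with $h=1/N$, the corresponding
orders are $N^d/\log N$ and $1/\log N$ (see \cite{Sc} for the variance).

For linear maps of $\bbT^2$ neither can be improved. The quantized map is
periodic \cite{HB}, and along a sparse sequence of $N$ its period is
$O(\log N)$ \cite{BoD}. Faure, Nonnenmacher and De Bi\`evre used the
resulting degeneracies to construct eigenstates with half of their mass on
a periodic orbit \cite{FND}. The same degeneracies give special eigenbases
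with variance of order $1/\log N$ \cite{Sc}, and eigenstates with
extremal sup norm \cite{KK}. Short periods and scars also occur for the
Walsh quantization of the piecewise linear baker's map \cite{AN}. We refer
to \cite{No} for a recent survey.

All of these constructions rely on linearity, and a nonlinear perturbation
is expected to replace the degenerate spectrum by one with random matrix
statistics \cite{MO,KM}. For nonlinear systems, concentration on a
hyperbolic periodic orbit has been obtained for quasimodes of logarithmic
width \cite{Br,EN}. For true eigenstates the closest result is due to
Kelmer \cite{K}. He observed that a perturbation commuting with the
quantum translations from an invariant isotropic lattice respects their
joint eigenspaces, and obtained in this way eigenstates of nonlinear
Anosov maps localized on co-isotropic tori. The subspaces involved have
dimension polynomially smaller than the whole space, so they have no
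bearing on the two estimates above.

This leaves the question of whether a smooth Anosov map which is not
smoothly conjugate to a linear one can have a logarithmic quantum period,
or attain the logarithmic bounds. As far as we know, no example was known.
In this paper we answer the question in the affirmative.

The setting is as follows. Fix $B\in\SL(2,\bbZ)$ with $\Tr B>2$, and let
$\lambda>1$ be its larger eigenvalue. For a real valued
$V\in C^\infty(\bbT^2)$ consider the symplectic map
\[\Phi(p,q)=\big(B^{-T}p+\nabla V(Bq),\;Bq\big),\qquad
(p,q)\in\bbT^2\times\bbT^2 .\]
It is a Hamiltonian perturbation of the linear map
$A(p,q)=(B^{-T}p,Bq)$, of the kind considered in \cite{K}, and it is
Anosov for every $V$. We call $V$ \emph{essential} if
\begin{equation}\label{eESS}
\sum_{t\in\bbZ}\hat V\big((B^T)^t\ell\big)\neq0
\quad\mbox{for some }\ell\in\bbZ^2\setminus\{0\}.
\end{equation}
In this case $\Phi$ is not $C^1$ conjugate to an affine map (proposition
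\ref{pNONLIN}). The standard quantization of $\Phi$ is a unitary operator
$\calU_N(\Phi)$ on a space $\calH_N$ of dimension $N^2$. We take the
semiclassical limit along the sequence
\[N_n=\Tr B^n=\lambda^n+\lambda^{-n}.\]

\begin{thm}\label{tPER}
Assume that $V$ is odd, and let $N=N_n$. Then
\[\calU_N(\Phi)^{4n}=I,\]
and each $4n$-th root of unity is an eigenvalue of multiplicity
\[\frac{N^2}{4n}+O(N)\sim\frac{\log\lambda}{4}\,\frac{N^2}{\log N}.\]
\end{thm}

The nonlinearity is thus invisible in the spectrum. It is visible in the
eigenstates. The Lagrangian torus $X=\set{(p,q)\,|\,q=0}$ is invariant
under $\Phi$ and contains the fixed point $z_0=(p_0,0)$, where
$p_0=(I-B^{-T})^{-1}\nabla V(0)$. Denote by $\mu_X$ and $\mu_{\bbT^4}$ the
Haar probability measures of $X$ and $\bbT^4$.

\begin{thm}\label{tSCAR}
Assume that $V$ is odd and essential. For each large $n$, every eigenspace
of $\calU_{N_n}(\Phi)$ contains a unit vector, such that as $n\to\infty$
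the Wigner distributions of these vectors converge to
\[\tfrac14\,\delta_{z_0}+\tfrac14\,\mu_X+\tfrac12\,\mu_{\bbT^4}.\]
\end{thm}

For $V=0$ the same construction gives
$\frac12\delta_{z_0}+\frac12\mu_{\bbT^4}$, as in \cite{FND}. So an
arbitrarily small essential odd perturbation disperses exactly one half of
the scar, and leaves the other half in place.

Our last result requires neither a symmetry of $V$ nor a degenerate
spectrum. Given an orthonormal basis of eigenstates $\psi_i$, the quantum
variance of an observable $f$ is
\[\sigma_N^2(f)=\frac1{N^2}\sum_i\Big|\langle\Op_N(f)\psi_i,\psi_i\rangle
-\int f\,d\mu_{\bbT^4}\Big|^2 .\]

\begin{thm}\label{tVAR}
For all $V$ outside a countable union of closed affine hyperplanes in
$C^\infty(\bbT^2)$, the function $V$ is essential and the spectrum of
$\calU_N(\Phi)$ is simple for every $N$. For such $V$, for $N=N_n$ large
and for $f=\cos(2\pi q_1)$, every eigenbasis satisfies
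\[\sigma_N^2(f)=\frac1{4n}\sim\frac{\log\lambda}{4\log N}.\]
\end{thm}

\begin{rem}\label{rEX}
Theorems \ref{tPER} and \ref{tSCAR} apply, for instance, to
\[B=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad
V(q)=\epsilon\sin(2\pi q_1),\qquad N=3,7,18,47,\ldots\]
with any $\epsilon\neq0$. Here (\ref{eESS}) holds for $\ell=(1,0)$, as the
positivity of the eigenvalues keeps $-\ell$ out of the orbit of $\ell$.
\end{rem}

\begin{rem}
The maps $\Phi$ are skew products, and like the examples of de la Llave
\cite{L} they have the same Lyapunov exponents as their linear part. The
construction needs two degrees of freedom. We make no claim about maps of
$\bbT^2$ or about geodesic flows.
\end{rem}

\section{Background: Kicked maps on the torus}
We recall the quantization procedure in the case at hand; the general
theory is in \cite{BD,HB,K}. Throughout, $e(x)=e^{2\pi ix}$ and
$\Delta_vF(x)=F(x+v)-F(x)$. For $x\in\bbR^2$ we write $|x|$ for its length
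and $\norm{x}$ for its distance to $\bbZ^2$.

\subsection{Classical dynamics}
The map $\Phi$ is $A$ followed by the kick
$(p,q)\mapsto(p+\nabla V(q),q)$. By Mather's criterion \cite{M}, a
diffeomorphism is Anosov if the operator it induces on continuous vector
fields has no spectrum on the unit circle. For $\Phi$ this operator is
block triangular, and the spectra of its two diagonal blocks lie on the
circles of radius $\lambda^{\pm1}$. Hence $\Phi$ is Anosov, whatever the
size of $V$.

We use two classical facts about the action of $B$ on $\bbT^2$ (see
\cite{PP}). Let $g\in C^\infty(\bbT^2)$ be real valued with mean zero. By
Liv\v{s}ic's theorem, if $g$ sums to zero over every periodic orbit, then
$g=w\circ B-w$ with $w$ continuous. By the central limit theorem,
$T^{-1/2}\sum_{0\leq t<T}g\circ B^t$ converges in distribution to a
centered Gaussian of variance
\begin{equation}\label{eCLT}
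\sum_{t\in\bbZ}\int g\cdot g\circ B^t
=\sum_{\omega}\Big|\sum_{\ell\in\omega}\hat g(\ell)\Big|^2,
\end{equation}
where $\omega$ runs over the orbits of $B^T$ in $\bbZ^2\setminus\{0\}$.

\subsection{Quantum observables}
The space of states is $\calH_N=\ell^2((\bbZ/N\bbZ)^2)$, with the counting
measure. For $m,\ell\in\bbZ^2$, the character
$e_{m,\ell}(p,q)=e(m\cdot p+\ell\cdot q)$ is quantized by the unitary
operator
\[\Op_N(e_{m,\ell})\psi(Q)=e\Big(\frac{m\cdot\ell}{2N}\Big)
e\Big(\frac{\ell\cdot Q}{N}\Big)\psi(Q+m),\]
and $\Op_N(f)$ is defined for smooth $f$ through its Fourier series. In
particular, a function of $q$ alone acts as multiplication by $f(Q/N)$.
One has $\Op_N(f)^*=\Op_N(\bar f)$ and
\begin{equation}\label{ePROD}
\norm{\Op_N(f)^*\Op_N(f)-\Op_N(|f|^2)}=O_f(1/N).
\end{equation}

\subsection{Quantum dynamics}
The propagator of $A$ is the permutation operator
$\calU_N(A)\psi=\psi\circ B^{-1}$, and the propagator of the kick is
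$e^{2\pi iN\Op_N(V)}$. Their product $\calU=\calU_N(\Phi)$ is given by
\[\calU\psi(Q)=e\big(NV(Q/N)\big)\psi(B^{-1}Q).\]
As in \cite{K}, the kick commutes with the operators $\Op_N(e_{0,\ell})$,
so $\calU$ permutes their joint eigenspaces, which here are lines. For
every $t\geq0$ we therefore have the exact formula
\begin{equation}\label{ePOW}
\calU^t\psi(Q)=e\Big(N\sum_{i=0}^{t-1}V(B^{-i}Q/N)\Big)\psi(B^{-t}Q).
\end{equation}

Let $\calO$ be an orbit of $B$ in $(\bbZ/N\bbZ)^2$, of length $\tau$, and
let $S_\calO=\sum_{Q\in\calO}V(Q/N)$. On $\ell^2(\calO)$ the propagator is
a cyclic shift with weights of modulus one. Its eigenvalues are
\begin{equation}\label{eEIG}
e\Big(\frac{NS_\calO+j}{\tau}\Big),\qquad j=0,\ldots,\tau-1,
\end{equation}
and its eigenvectors have constant modulus on $\calO$.

\subsection{Limiting measures}
The Wigner distribution of $\psi\in\calH_N$ is the functional
$\calW_N(\psi)(f)=\langle\Op_N(f)\psi,\psi\rangle$. For a bounded sequence
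of states, it is enough to test convergence on the characters
$e_{m,\ell}$. We also need the following standard fact.

\begin{lem}\label{lSING}
Let $\psi,\psi'\in\calH_N$ be bounded sequences whose Wigner distributions
converge to mutually singular measures $\mu,\mu'$. Then
$\calW_N(\psi+\psi')\to\mu+\mu'$.
\end{lem}
\begin{proof}
Choose a smooth $0\leq\chi\leq1$ with $\int\chi\,d\mu$ and
$\int(1-\chi)\,d\mu'$ both less than $\epsilon^2$, and write
\[\langle\Op_N(f)\psi,\psi'\rangle=\langle\Op_N(f\chi)\psi,\psi'\rangle
+\langle\psi,\Op_N(\bar f(1-\chi))\psi'\rangle .\]
By (\ref{ePROD}), both terms are $O_f(\epsilon)$ in the limit.
\end{proof}

\section{Dynamics on the torus and on the lattice}
Fix eigenvectors $v_\pm$ with $Bv_\pm=\lambda^{\pm1}v_\pm$, and write
$x=u(x)v_++s(x)v_-$ for $x\in\bbR^2$. Both eigendirections are irrational.
The form $u(x)s(x)$ is proportional to the integral form $\det(x,Bx)$, so
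there is $c_0>0$ with
\begin{equation}\label{eNORM}
|u(x)s(x)|\geq c_0\qquad\mbox{for all }x\in\bbZ^2\setminus\{0\}.
\end{equation}

\subsection{Nonlinearity}\label{sNONLIN}
Let $\partial_\pm$ be the derivative along $v_\pm$, and put
\[W=\partial_+\partial_-V .\]
The operator $\partial_+\partial_-$ multiplies the $\ell$-th Fourier
coefficient by $-4\pi^2(\ell\cdot v_+)(\ell\cdot v_-)$. This factor is
constant on the orbits of $B^T$, and is nonzero for $\ell\neq0$. Hence, if
$V$ is essential, the variance (\ref{eCLT}) is positive both for $W$ and
for $\partial_+\partial_-W$.

\begin{prop}\label{pNONLIN}
If $V$ is essential, then $\Phi$ is not $C^1$ conjugate to an affine map
of $\bbT^4$.
\end{prop}
\begin{proof}
The Birkhoff sums of $W$ are unbounded by the central limit theorem. So by
Liv\v{s}ic's theorem there are $q$ and $\tau$ with $B^\tau q=q$ and
$\sum_{i=1}^\tau W(B^iq)\neq0$. With $S=\sum_{i=1}^\tau V\circ B^i$ we have
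\[\Phi^\tau(p,q)=\big((B^{-T})^\tau(p+\nabla S(q)),\;B^\tau q\big).\]
The map induced on the fiber over our point $q$ is affine and hyperbolic,
so it has a fixed point $z$.

If $d\Phi^\tau(z)$ were diagonalizable, it would have an eigenvector
$(\xi,v_+)$ with eigenvalue $\lambda^\tau$, that is,
\[\big(\lambda^\tau(B^T)^\tau-I\big)\xi=S''(q)v_+ .\]
The left side is orthogonal to $v_-$, while the inner product of the right
side with $v_-$ is $\sum_{i=1}^\tau W(B^iq)\neq0$. Thus $d\Phi^\tau(z)$ is
not diagonalizable.

On the other hand, the action on homology shows that the linear part of an
affine map conjugate to $\Phi$ is similar to $A$. A $C^1$ conjugacy would
make $d\Phi^\tau(z)$ similar to $A^\tau$, which is diagonalizable.
\end{proof}

\subsection{Dynamics modulo $N$}
From now on $N=N_n$, unless stated otherwise. The Cayley--Hamilton theorem
gives $B^n+B^{-n}=NI$, and hence
\begin{equation}\label{eHALF}
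B^{2n}\equiv-I\pmod N .
\end{equation}
This is the source of the short periods of the linear map (cf.\
\cite{BoD}). We record three further properties of this choice of $N$.
They hold for $B^T$ as well.

\begin{lem}\label{lLAT}
There is $\delta_0>0$, depending only on $B$, such that the following
holds.
\begin{enumerate}
\item If $x,x'\in\bbZ^2$ have length at most $\delta_0\sqrt N$, if
$|t|\leq n$ and $B^tx\equiv x'\pmod N$, then $B^tx=x'$.
\item For $x\in\bbZ^2$ and $i\in\bbZ$ we have
$\norm{B^{-i}x/N}\ll|x|\lambda^{-d(i,n)}$, where $d$ is the distance in
$\bbZ/2n\bbZ$.
\item For fixed $m\in\bbZ^2\setminus\{0\}$, the points $B^{-n}m/N$
converge to $x_m=s(m)v_-$. This point is not in $\bbZ^2$, and
$x_m\equiv-u(m)v_+\pmod{\bbZ^2}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the integer vector $z=(B^tx-x')/N$ satisfies
\[|u(z)s(z)|\ll\lambda^{|t|}\delta_0^2/N\leq\delta_0^2,\]
so for small $\delta_0$ it vanishes by (\ref{eNORM}). For (2), by
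(\ref{eHALF}) both sides depend only on $i$ modulo $2n$. For $|i|\leq n$
the left side is $O(|x|\lambda^{|i|-n})$, and $n-|i|=d(i,n)$. Part (3)
follows from $\lambda^n/N\to1$ and the irrationality of the
eigendirections.
\end{proof}

\subsection{The phase at half period}
By (\ref{ePOW}) and (\ref{eHALF}),
\begin{equation}\label{eF}
\calU^{2n}\psi(Q)=e(F(Q))\psi(-Q),\qquad
F(Q)=N\sum_{i=0}^{2n-1}V(B^{-i}Q/N).
\end{equation}
The phase $F$ is large and irregular, but suitable third differences of it
have a limit. Fix $m\in\bbZ^2\setminus\{0\}$. The two expressions for
$x_m$ show that $\norm{B^tx_m}\ll_m\lambda^{-|t|}$, so
\[D_m(y)=\sum_{t\in\bbZ}\big(W(B^t(y+x_m))-W(B^ty)\big)\]
is a continuous function on $\bbT^2$.

\begin{lem}\label{lDIFF}
Fix $\alpha,\beta\in\bbZ^2$ and an integer $r\geq0$. Let $a,b$ be integers
with $a+b=n-2r$. Then, as $\min(a,b)\to\infty$, uniformly in $Q$,
\[\Delta_{B^a\alpha}\Delta_{B^{-b}\beta}\Delta_mF(Q)
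=-\lambda^{2r}s(\alpha)u(\beta)\,D_m(B^{-n}Q/N)+o(1).\]
\end{lem}
\begin{proof}
Put $y=B^{-n}Q/N$, and write $i=n+t$ in (\ref{eF}). The left side becomes
\[\sum_{t=-n}^{n-1}N\,(\Delta_{\alpha_t}\Delta_{\beta_t}\Delta_{m_t}V)(B^{-t}y),\]
where the increments, which matter only modulo $\bbZ^2$, are
\[\alpha_t=\frac{B^{a-n-t}\alpha}{N},\quad
\beta_t=\frac{B^{-b-n-t}\beta}{N}\equiv-\frac{B^{n-b-t}\beta}{N},\quad
m_t=\frac{B^{-n-t}m}{N}.\]
By lemma \ref{lLAT}(2),
\[\norm{\alpha_t}\ll\lambda^{-d(t,a)},\qquad
\norm{\beta_t}\ll\lambda^{-d(t,-b)},\qquad\norm{m_t}\ll\lambda^{-|t|}.\]
Since $a+b\leq n$, we have $d(t,a)+d(t,-b)\geq d(a,-b)=a+b$. The $t$-th
term is thus $O(N\lambda^{-a-b-|t|})=O(\lambda^{2r-|t|})$, and it is
enough to treat each fixed $t$.

For fixed $t$, as $n-a$ and $n-b$ tend to infinity,
\[\alpha_t=\lambda^{t-a}\big(s(\alpha)v_-+o(1)\big),\qquad
\beta_t\equiv-\lambda^{-t-b}\big(u(\beta)v_++o(1)\big),\]
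while $m_t\to B^{-t}x_m$ and $N\lambda^{-a-b}\to\lambda^{2r}$. By Taylor's
formula the $t$-th term equals
\[-\lambda^{2r}s(\alpha)u(\beta)\big(W(B^{-t}(y+x_m))-W(B^{-t}y)\big)+o(1),\]
uniformly in $y$.
\end{proof}

The hypothesis (\ref{eESS}) enters the proof of theorem \ref{tSCAR} only
through the next lemma, which is proved in appendix \ref{sATOM}.

\begin{lem}\label{lATOM}
If $V$ is essential, every level set of $D_m$ has Lebesgue measure zero.
\end{lem}

\section{Short periods and scarring}

\subsection{Proof of Theorem \ref{tPER}}
By (\ref{eHALF}) and the oddness of $V$,
\[V(B^{-i-2n}Q/N)=-V(B^{-i}Q/N).\]
So for $t=4n$ the terms of the sum in (\ref{ePOW}) cancel in pairs. As
$B^{4n}\equiv I\pmod N$, we get $\calU^{4n}=I$. (A cancellation of this
sort, between two consecutive kicks, is familiar from the antiresonance of
the kicked rotor \cite{IS}. Here the kicks which cancel are $2n$ steps
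apart, and it is the invariant isotropic lattice that lets them commute
with all the kicks in between.)

The multiplicity of a $4n$-th root of unity $\zeta$ is now
\[\frac1{4n}\sum_{t\bmod 4n}\zeta^{-t}\Tr\calU^t .\]
The term $t=0$ gives $N^2/4n$. For any other $t$ we have
$B^t\equiv\pm B^j$ with $|j|\leq n$ and $\pm B^j\neq I$. By (\ref{ePOW}),
$|\Tr\calU^t|$ is at most the number of fixed points of $\pm B^j$ modulo
$N$, which is at most $|\det(B^j\mp I)|\leq4\lambda^{|j|}$. These bounds
add up to $O(N)$. \qed

\begin{rem}
The theorem is optimal in this family, up to a factor of $4$. For any $V$
and any integer $N\geq2$, the orbits of length at most
$\log N/\log\lambda$ contain $O(N)$ points in all, so there are at most
$N^2\log\lambda/\log N+O(N)$ orbits. By (\ref{eEIG}), this number bounds
every multiplicity, as well as the difference between the number of
eigenvalues in an arc and its expected value.
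\end{rem}

\begin{rem}
Let $V$ be odd and let $N$ be any integer for which $-I$ is a power of $B$
modulo $N$. Then $\calO=-\calO$ and $S_\calO=0$ for every orbit, so
$\calU_N(\Phi)$ is unitarily equivalent to $\calU_N(A)$. This applies to
every odd prime $N$ modulo which $\Tr B+2$ is not a square. Indeed, if the
order of $B$ were odd, then $B\equiv C^2$ for a power $C$ of $B$, and
$\Tr B+2\equiv(\Tr C)^2$. So the order is even, and $-I$ is the only
involution in $\SL(2,\bbZ/N\bbZ)$. For the map of remark \ref{rEX}, this
covers half of all primes.
\end{rem}

\subsection{Proof of Theorem \ref{tSCAR}}
Following \cite{FND}, we obtain an eigenstate by averaging a wave packet
over a period. We then divide the period into four quarters. In the first
the packet stays at $z_0$ (proposition \ref{pPOINT}). In the second and
the fourth it is spread over $\bbT^4$ (proposition \ref{pVOL}). In the
third its position returns to the origin, but its momentum does not
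refocus (proposition \ref{pFIB}).

Fix a nonzero smooth function $\rho\geq0$ with compact support in the open
rectangle $\Omega=\set{x\,|\,1<u(x)<\lambda,\;1<s(x)<\lambda}$. Let
$L=\delta\sqrt N$, where the constant $\delta$ is so small that
$\delta\Omega$ lies in the ball of radius $\delta_0$. We identify
functions on $(\bbZ/N\bbZ)^2$ supported within $o(N)$ of the origin with
functions on $\bbZ^2$, and set
\[\varphi(Q)=c_N\,\rho(Q/L)\,e(p_0\cdot Q),\qquad\varphi_t=\calU^t\varphi,\]
with $c_N\asymp1/L$ chosen so that $\varphi$ is a unit vector.

\begin{lem}\label{lDISJ}
The states $\varphi_t$, for $t$ modulo $4n$, have disjoint supports.
\end{lem}
\begin{proof}
Otherwise, by (\ref{eHALF}), there are $Q,Q'\in L\Omega$ with
$B^jQ\equiv\pm Q'$, where $|j|\leq n$ and $j\neq0$ if the sign is
positive. By lemma \ref{lLAT}(1) this is an equality, so
$\lambda^ju(Q)=\pm u(Q')$. This is impossible, since $u(Q)$ and $u(Q')$
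both lie in $(L,\lambda L)$.
\end{proof}

Let $\zeta$ be a $4n$-th root of unity. By theorem \ref{tPER} and lemma
\ref{lDISJ},
\[\psi=\frac1{\sqrt{4n}}\sum_{t\bmod4n}\zeta^{-t}\varphi_t\]
is a unit eigenvector with eigenvalue $\zeta$. Let
$J=\set{j\in\bbZ\,|\,|j|\leq n/2-\sqrt n}$ and
\[\psi_\kappa=\frac1{\sqrt{4n}}\sum_{j\in J}\zeta^{-\kappa n-j}
\varphi_{\kappa n+j},\qquad\kappa=0,1,2,3.\]
Only $O(\sqrt n)$ values of $t$ are omitted, so
$\psi=\psi_0+\psi_1+\psi_2+\psi_3+o(1)$ in norm. Since
$L\asymp\lambda^{n/2}$, for $j\in J$ we have
\begin{equation}\label{eSCALE}
\lambda^{|j|}/L\ll\lambda^{-\sqrt n},\qquad
\lambda^{|j|}L/N\ll\lambda^{-\sqrt n}.
\end{equation}
All the estimates below are uniform in $j\in J$ and in $\zeta$.

\begin{lem}\label{lPACK}
Fix $m\in\bbZ^2$. For $j\in J$,
\[\varphi_j(\cdot+m)=e(m\cdot p_0)\varphi_j+o(1)\]
in norm. If $n$ is large, the support of $\varphi_j(\cdot+m)$ is disjoint
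from that of $\varphi_{j'}$ for every other $j'\in J$.
\end{lem}
\begin{proof}
We have $\varphi_j(Q)=c_N\rho(B^{-j}Q/L)e(\theta_j(Q))$, where the smooth
functions $\theta_j$ on $\bbR^2$ are determined by
\[\theta_0(x)=p_0\cdot x,\qquad\theta_{j+1}(x)=\theta_j(B^{-1}x)+NV(x/N).\]
By the definition of $p_0$, the vectors $w_j(x)=\nabla\theta_j(B^jx)-p_0$
satisfy $w_0=0$ and
\[w_{j+1}(x)=B^{-T}w_j(x)+\nabla V(B^{j+1}x/N)-\nabla V(0).\]
Iterating forwards or backwards, we get for $|x|\ll L$
\[|w_j(x)|\ll\sum_{i=0}^{|j|}\lambda^{|j|-i}\cdot\frac{\lambda^iL}{N}
\ll n\lambda^{-\sqrt n}.\]
Since $|B^{-j}m|=o(L)$, it follows that
$\Delta_m\theta_j=m\cdot p_0+o(1)$ at the $O(L^2)$ points where
$\varphi_j$ or its translate is nonzero. At these points the amplitude
$\rho(B^{-j}Q/L)$ changes by $o(1)$. This proves the first claim.

By (\ref{eSCALE}) all the supports lie within $o(N)$ of the origin, so we
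may compare them in $\bbZ^2$. On the support of $\varphi_j$, the ratio
$u/(\lambda^jL)$ lies in a fixed compact subset of $(1,\lambda)$. Distinct
supports are therefore at distance $\gg\lambda^{\sqrt n}$ from each other.
\end{proof}

\begin{prop}\label{pPOINT}
$\calW_N(\psi_0)\to\frac14\delta_{z_0}$.
\end{prop}
\begin{proof}
On the support of $\psi_0$ we have $e(\ell\cdot Q/N)=1+o(1)$. By lemma
\ref{lPACK} the terms with $j\neq j'$ in $\calW_N(\psi_0)(e_{m,\ell})$
vanish, and the others add up to $\frac{|J|}{4n}e(m\cdot p_0)+o(1)$.
\end{proof}

\begin{lem}\label{lEQUI}
For $j\in J$, the points $B^{-n}Q/N$, taken with the weights
$|\varphi_j(Q)|^2$, become equidistributed in $\bbT^2$ as $n\to\infty$.
\end{lem}
\begin{proof}
Fix $\ell\neq0$ and let $\xi=(B^T)^{j-n}\ell/N$. By lemma \ref{lLAT}(3)
for $B^T$, the point $(B^T)^{-j}\xi$ stays away from $\bbZ^2$. Hence
$\norm{\xi}\gg\lambda^{-|j|}$, and $L\norm{\xi}\to\infty$ by
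(\ref{eSCALE}). By Poisson summation, the Weyl sum at frequency $\ell$ is
\[c_N^2\sum_{Q\in\bbZ^2}\rho^2(Q/L)e(\xi\cdot Q)
=c_N^2L^2\sum_{k\in\bbZ^2}\widehat{\rho^2}\big(L(k-\xi)\big)=o(1).\qedhere\]
\end{proof}

\begin{prop}\label{pVOL}
$\calW_N(\psi_1+\psi_3)\to\frac12\mu_{\bbT^4}$.
\end{prop}
\begin{proof}
The state $\psi_1+\psi_3$ is a combination of the $\varphi_{j\pm n}$ with
$j\in J$. Since $B^n\equiv-B^{-n}$, the measure $|\varphi_{j\pm n}|^2$ is
the image of $|\varphi_j|^2$ under $\mp B^{-n}$. For $m=0$ the operator
$\Op_N(e_{m,\ell})$ is a multiplication, and the claim follows from lemmas
\ref{lDISJ} and \ref{lEQUI}.

Now let $m\neq0$. Every point $Q$ in the support of $\psi_1+\psi_3$
satisfies $\norm{B^{-n}Q/N}=o(1)$, by (\ref{eSCALE}). If $Q$ and $Q+m$
were both in the support we would get $\norm{B^{-n}m/N}=o(1)$, contrary to
lemma \ref{lLAT}(3). Hence $\calW_N(\psi_1+\psi_3)(e_{m,\ell})=0$ for
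large $n$.
\end{proof}

For the remaining quarter we need cancellation in an exponential sum. We
obtain it by applying van der Corput differencing twice, along the
unstable and the stable directions.

\begin{lem}\label{lSUM}
Let $V$ be essential and fix $m\neq0$. Then, for $j\in J$,
\[\Sigma_j:=\sum_Q|\varphi_j(Q)|^2e(\Delta_mF(Q))=o(1).\]
\end{lem}
\begin{proof}
Let $(1,\vartheta)$ span the unstable direction, and put
\[\alpha_h=(h,0),\qquad\beta_k=(k,\lfloor k\vartheta\rfloor).\]
Then $s(\alpha_h)=hs(\alpha_1)$ with $s(\alpha_1)\neq0$, the numbers
$s(\beta_k)$ are bounded, and $u(\beta_k)=c_1k+c_2\{k\vartheta\}$ with
$c_1\neq0$. We claim that
\begin{equation}\label{eWEYL}
E_K(z):=\frac1K\sum_{k=1}^Ke(z\,u(\beta_k))\longrightarrow0
\qquad(K\to\infty)
\end{equation}
unless $zc_1\in\bbZ+\vartheta\bbZ$. Indeed, as $k\vartheta$ is
equidistributed modulo one, the function $x\mapsto e(zc_2\{x\})$ can be
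replaced by a trigonometric polynomial with an arbitrarily small error.
What remains is a finite combination of geometric sums with ratios
different from $1$.

Fix positive integers $H,r,K$, and set
\[a=\lfloor n/2\rfloor+j-r,\qquad b=\lceil n/2\rceil-j-r.\]
Then $a+b=n-2r$ and $a,b\geq\sqrt n-r-1$. For $1\leq h\leq H$ and
$1\leq k\leq K$ consider the shifts
\[\gamma_{h,k}=B^a\alpha_h+B^{-b}\beta_k .\]
When $n$ is large we have $|B^{-j}\gamma_{h,k}|\ll H\lambda^{-r}L$, with a
constant independent of $H,r,K$. Translation by $\gamma_{h,k}$ thus
changes the weights $|\varphi_j(Q)|^2=c_N^2\rho^2(B^{-j}Q/L)$ by
$O(H\lambda^{-r})$ in $\ell^1$, and so
\[\Sigma_j=\sum_Q|\varphi_j(Q)|^2M(Q)+O(H\lambda^{-r}),\]
where $M(Q)$ is the average over $h,k$ of
$G_{h,k}=e(\Delta_mF(Q+\gamma_{h,k}))$.

Applying the Cauchy--Schwarz inequality twice,
\[|M(Q)|^4\leq\frac1{H^2K^2}\sum_{h,h',k,k'}
G_{h,k}\,\overline{G_{h',k}}\;\overline{G_{h,k'}}\,G_{h',k'} .\]
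The phase of the summand is
\[\Delta_{B^a(\alpha_h-\alpha_{h'})}\Delta_{B^{-b}(\beta_k-\beta_{k'})}
\Delta_mF(Q+\gamma_{h',k'}),\]
and lemma \ref{lDIFF} applies to it. Moreover
$\norm{B^{-n}\gamma_{h',k'}/N}=o(1)$ by lemma \ref{lLAT}(2). Since $D_m$
is uniformly continuous, we get
\[|M(Q)|^4\leq\frac1{H^2}\sum_{h,h'}
\Big|E_K\big(\lambda^{2r}(h'-h)s(\alpha_1)D_m(B^{-n}Q/N)\big)\Big|^2+o(1).\]
By Jensen's inequality and lemma \ref{lEQUI},
\[\limsup_{n\to\infty}\,\max_{j\in J}|\Sigma_j|\leq
I_K^{1/4}+O(H\lambda^{-r}),\]
where
\[I_K=\frac1{H^2}\sum_{h,h'}\int_{\bbT^2}
\Big|E_K\big(\lambda^{2r}(h'-h)s(\alpha_1)D_m(y)\big)\Big|^2dy .\]
The exceptional set in (\ref{eWEYL}) is countable. So by lemma
\ref{lATOM}, for $h\neq h'$ the integrand tends to zero almost everywhere
as $K\to\infty$, and therefore $I_K\to1/H$. The lemma follows on letting
$K\to\infty$, then $r\to\infty$ and finally $H\to\infty$.
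\end{proof}

\begin{prop}\label{pFIB}
$\calW_N(\psi_2)\to\frac14\mu_X$.
\end{prop}
\begin{proof}
By (\ref{eF}), $\varphi_{2n+j}(Q)=e(F(Q))\varphi_j(-Q)$. As in proposition
\ref{pPOINT}, the factor $e(\ell\cdot Q/N)$ may be dropped and the terms
with $j\neq j'$ vanish. Replacing $Q$ by $-Q$ and using that $F$ is odd,
\[\calW_N(\psi_2)(e_{m,\ell})=\frac1{4n}\sum_{j\in J}\sum_Q
e(-\Delta_{-m}F(Q))\,\varphi_j(Q-m)\overline{\varphi_j(Q)}+o(1).\]
For $m=0$ this tends to $1/4$. For $m\neq0$, lemma \ref{lPACK} replaces
$\varphi_j(Q-m)$ by $e(-m\cdot p_0)\varphi_j(Q)$, and then each inner sum
is $o(1)$ by lemma \ref{lSUM} applied to $-m$. These limits are the
Fourier coefficients of $\frac14\mu_X$.
\end{proof}

The measures $\delta_{z_0}$, $\mu_X$ and $\mu_{\bbT^4}$ are mutually
singular. Theorem \ref{tSCAR} now follows from propositions \ref{pPOINT},
\ref{pVOL} and \ref{pFIB}, together with lemma \ref{lSING}. \qed

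\subsection{Proof of Theorem \ref{tVAR}}
Let first $N$ be arbitrary. The eigenvalues (\ref{eEIG}) coming from one
orbit are distinct. If two orbits $\calO\neq\calO'$, of lengths $\tau$ and
$\tau'$, have an eigenvalue in common, then
$S_\calO/\tau-S_{\calO'}/\tau'$ is rational. As the orbits are disjoint,
this expression is a nonzero continuous linear functional of $V$. There
are countably many choices for $N$, for the two orbits and for the
rational value. So the spectrum is simple for all $N$ once $V$ avoids a
countable union of closed affine hyperplanes. Removing one more hyperplane
ensures (\ref{eESS}).

Now let $N=N_n$. When the spectrum is simple, each eigenstate is supported
on a single orbit and has constant modulus there, and an orbit of length
$\tau$ carries $\tau$ eigenstates. Since $B^{4n}\equiv I$, we get for
$f=\cos(2\pi\ell\cdot q)$, with $\ell=(1,0)$,
\begin{eqnarray*}
\sigma_N^2(f)&=&\frac1{N^2}\sum_Q
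\Big|\frac1{4n}\sum_{t\bmod4n}f(B^tQ/N)\Big|^2\\
&=&\frac1{4n}\sum_{t\bmod4n}\frac1{N^2}\sum_Qf(Q/N)f(B^tQ/N)\\
&=&\frac1{8n}\,\#\set{(t,\pm)\,\big|\,(B^T)^t\ell\equiv\pm\ell\pmod N}.
\end{eqnarray*}
By (\ref{eHALF}) and lemma \ref{lLAT}(1) for $B^T$, when $n$ is large the
only such pairs are $(0,+)$ and $(2n,-)$. Hence $\sigma_N^2(f)=1/4n$. \qed

\begin{rem}
Each of the functionals above is nonzero on trigonometric polynomials. By
Baire's theorem, applied to the functions which extend boundedly and
holomorphically to a fixed complex neighborhood of $\bbT^2$, there are
real analytic $V$ for which theorem \ref{tVAR} holds.
\end{rem}

\appendix
\section{Proof of Lemma \ref{lATOM}}\label{sATOM}
We show that the increments of $D_m$ along the stable direction are
governed by Birkhoff sums of $g=\partial_+\partial_-W$, and so are rarely
zero. Write $x=x_m$. For an integer $T>0$,
\[\Delta_{B^Tx}D_m(y)=\sum_{t\in\bbZ}
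\big(\Delta_{B^{t+T}x}\Delta_{B^tx}W\big)(B^ty),\]
where in this appendix $B^T$ denotes the $T$-th power of $B$.

Since $\norm{B^tx}\ll\lambda^{-|t|}$, the terms with $t>0$ or $t<-T$ add
up to $O(\lambda^{-T})$. For $-T\leq t\leq0$, lemma \ref{lLAT}(3) gives
\[B^{t+T}x=\lambda^{-t-T}s(m)v_-,\qquad
B^tx\equiv-\lambda^tu(m)v_+\pmod{\bbZ^2},\]
so by Taylor's formula the $t$-th term is
\[-\lambda^{-T}u(m)s(m)\big(g(B^ty)+O(\lambda^{-t-T}+\lambda^t)\big).\]
Summing over $t$, we obtain, uniformly in $y$ and $T$,
\begin{equation}\label{eINC}
\Delta_{B^Tx}D_m(y)=-\lambda^{-T}u(m)s(m)
\Big(\sum_{t=-T}^0g(B^ty)+O(1)\Big).
\end{equation}
Here $u(m)s(m)\neq0$, and as we saw in section \ref{sNONLIN} the variance
(\ref{eCLT}) of $g$ is positive. By the central limit theorem, the measure
of the set on which (\ref{eINC}) vanishes tends to zero as $T\to\infty$.

Now let $Z$ be a level set of $D_m$. The increment (\ref{eINC}) vanishes
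on $Z\cap(Z-B^Tx)$. As $B^Tx\to0$, the measure of this intersection tends
to the measure of $Z$. Hence $Z$ has measure zero. \qed

\end{document}
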